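\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}\newcommand{\cM}{{\cal M}}\newcommand{\cO}{{\cal O}}
\newcommand{\cV}{{\cal V}}\newcommand{\cW}{{\cal W}}\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\gp}{\mathfrak p}\newcommand{\gq}{\mathfrak q}
\newcommand{\g}{\mathfrak g}\newcommand{\gb}{\mathfrak b}
\newcommand{\A}{\mathbb A}\newcommand{\CCC}{\mathbb C}\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Bunb}{\overline{\on{Bun}}}
\newcommand{\Nilp}{{\on{Nilp}}}\newcommand{\Shv}{\on{Shv}}
\newcommand{\Sp}{\on{Sp}}\newcommand{\CC}{\on{CC}}\newcommand{\LS}{\on{LS}}
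\newcommand{\End}{\on{End}}\newcommand{\Spec}{\on{Spec}}
\newcommand{\ev}{\on{ev}}\newcommand{\Id}{\on{Id}}\renewcommand{\H}{\on{H}}
\newcommand{\<}{\langle}\renewcommand{\>}{\rangle}
\newtheorem{Lm}{Lemma}\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}\newtheorem{Cor}{Corollary}
\newenvironment{Prf}{\par\noindent{\it Proof }}{$\square$\par\medskip}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
\newcommand{\Sect}[1]{\bigskip\bigskip\centerline{\scshape #1}\nopagebreak}
\newcommand{\No}[1]{\par\medskip\noindent #1\ }

\begin{document}
\title{Good reduction and characteristic cycles of Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a connected reductive group and $\sigma$ an irreducible $\check G$-local system on a smooth projective curve of genus $g\ge 2$. We prove that the characteristic cycle of the Hecke eigensheaf of $\sigma$ is the zero fibre of the Hitchin map, with its scheme multiplicities. In characteristic zero this settles a question of Gaitsgory and Raskin for all $G$. In characteristic $p$, under the usual restrictions on $p$, it follows from a good reduction theorem: specialization of automorphic sheaves from characteristic zero commutes with non-characteristic restriction and with characteristic cycles. In particular, we obtain the generic rank of the eigensheaf, which for $\on{GSp}_4$ is $2^{17(g-1)}$.
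\end{abstract}

\Sect{0. Introduction}

\No{0.1} Geometric Whittaker and Bessel models (\cite{FGV}, \cite{Ly}) give access to automorphic sheaves through their Fourier coefficients. For $\on{GL}_n$ such coefficients suffice to write the sheaves down. For $\on{GSp}_4$, the group studied in \cite{Ly}, and for a general reductive group $G$, Hecke eigensheaves are now known to exist, but by an indirect route. In characteristic zero they come from the geometric Langlands equivalence \cite{GR5}. In characteristic $p$ they are obtained as nearby cycles \cite{GR2}, and their nonvanishing is proved in \cite{OA}. The purpose of this paper is to determine their characteristic cycles.

Let $X$ be a smooth projective curve of genus $g\ge2$, and $\sigma$ an irreducible $\check G$-local system on $X$. Write $\cF_\sigma$ for the perverse Hecke eigensheaf on $\Bun_G$ with eigenvalue $\sigma$ and one-dimensional first Whittaker coefficient. Let $\Nilp\subset T^*\Bun_G$ be the scheme-theoretic zero fibre of the Hitchin map. The singular support of $\cF_\sigma$ lies in $\Nilp$, as conjectured by Laumon \cite{La} and proved in \cite{AG1}. The characteristic cycle is a finer invariant. It records the generic rank and the total dimensions of vanishing cycles, which in characteristic $p$ include Swan conductors. The expected formula is
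\begin{equation}\label{main}
\CC(\cF_\sigma)=[\Nilp].
\end{equation}

In characteristic zero, Beilinson and Drinfeld proved (\ref{main}) for opers \cite{BD}. Gaitsgory and Raskin proved it when $\sigma$ lies in the neutral component of the stack of local systems, hence for all $\sigma$ when $G$ has connected center, and they expect it in general (\cite{GR1}, Sect.~6). Rayan has recently proved it for central quotients of $\on{SL}_n$ \cite{Ra}. In characteristic $p$ the case of $\on{GL}_2$ goes back to Drinfeld and Deligne (cf. \cite{La}). For general $G$ we know of no earlier determination even of the generic rank.

\No{0.2} Our main result is Theorem~\ref{Th_CC}: formula (\ref{main}) holds for every $G$ and every irreducible $\sigma$, in characteristic zero and in every characteristic $p$ satisfying condition (H) of 1.1. So the cycle depends neither on $\sigma$ nor on $\ell$. If $d_i$ are the degrees of the basic invariants of $G$, the generic rank of $\cF_\sigma$ is $\prod_i d_i^{(2d_i-1)(g-1)}$.

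The main difficulty is the passage to characteristic $p$, because nearby cycles in mixed characteristic do not preserve characteristic cycles. For example, a Kummer local system of order $p$ on $\Gm$ has zero nearby cycles. A sheaf can also lose only part of its rank, so nonvanishing of $\cF_\sigma$ does not by itself determine the cycle. Theorem~\ref{Th_good} shows that no such loss occurs for automorphic sheaves. It applies to the canonical lift of any irreducible perverse sheaf with nilpotent singular support, cuspidal or not.

\No{0.3} The proof of Theorem~\ref{Th_good} starts from a single sheaf, the direct image $\Delta_!\Qlb$ under the diagonal of $\Bun_G$. We compactify the diagonal by a variant of the Drinfeld--Lafforgue--Vinberg construction. As for the stacks $\Bunb_R$ of (\cite{Ly}, 1.2.3), one can modify a point of the compactification, at a general point of $X$, by the stabilizer of its value there. These modifications make the compactification locally a product in every non-nilpotent direction (Proposition~\ref{Pp_key}). By \cite{AG2}, Hecke functors produce from $\Delta_!\Qlb$ the unit of a self-duality of the automorphic category. This transfers the local acyclicity from one sheaf to all of them.

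Several ideas here are borrowed. Generic Hecke modifications come from \cite{FGV}. Detecting a non-nilpotent Higgs field by a modification at one point is the idea of Nadler and Yun \cite{NY}. The analogy between $(\Bun_G,\Nilp)$ and a proper variety with its zero section is stressed in \cite{AG2}. The compactified diagonal is used in \cite{GR2} to prove local acyclicity of $\Delta_!\Qlb$ over the Witt vectors; we need acyclicity relative to test functions. Local constancy of the Betti category in complex families of curves is proved in \cite{FK}.

In characteristic zero we apply the Koszul construction of \cite{BD} to minuscule Weyl modules. A route through critical localization is proposed in (\cite{Ra}, Appendix~B), conditionally on a hypothesis stated there. Our argument needs only the spectral support of the localization, since the Whittaker normalization fixes the remaining constant.

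\Sect{1. The compactified diagonal and its Hecke symmetries}

\No{1.1} {\scshape Notation} Let $G$ be a split connected reductive group with Lie algebra $\g$. Fix a maximal torus $T$ and opposite Borel subgroups $B,B^-$ with unipotent radicals $N,N^-$. Let $k$ be an algebraically closed field of characteristic $p$. We assume throughout:

\smallskip\noindent
(H) $p>2$ does not divide the order of the Weyl group, and the conditions of (\cite{AG1}, 14.4.1 and D.1.1), under which the $\ell$-adic theory is developed, hold.

\smallskip\noindent
For a given $G$ this excludes finitely many primes.

Let $R_0$ be the ring of Witt vectors of $k$, $K$ an algebraic closure of its fraction field, and $R$ the integral closure of $R_0$ in $K$. Let $X$ be a smooth projective curve over $R_0$ with geometrically connected fibres of genus $g\ge2$. Any such curve over $k$ lifts to $R_0$. Write $\Omega$ for the canonical bundle and $\Bun$ for the stack of $G$-bundles on $X$. Products are taken over $R_0$. A {\it chart} is an affine scheme $U$ with a smooth map to $\Bun$ of constant relative dimension.

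Fix $\ell\ne p$. Write $\Shv$ for the category of ind-constructible $\Qlb$-sheaves, as in \cite{AG1}. On a stack, constructibility and cycles are understood chartwise. We trivialize Tate twists, and we trivialize the half-twist of \cite{GR1} by a square root of $\Omega$. Singular supports and characteristic cycles are those of Beilinson and Saito (\cite{Be}, \cite{Sa}), extended to $\ell$-adic sheaves in \cite{UYZ}, \cite{Ba}. Perverse sheaves have effective cycles.

\No{1.2} By (H), the invariants of $\g^*$ form a polynomial algebra over $R_0$, compatibly with base change. Let $d_i$ be the degrees of its homogeneous generators. Let $U$ be a chart of dimension $n$ over $R_0$, with bundle $\cE$. The Higgs fields $\xi\in\H^0(X,\g^*_{\cE}\otimes\Omega)$ form a closed subscheme of $T^*U$, the kernel of $T^*U\to T^*(U/\Bun)$. Inside it, $\Nilp_U$ is the zero fibre of the Hitchin map to $\oplus_i\H^0(X,\Omega^{d_i})$. Both geometric fibres of $\Nilp_U$ over $R_0$ have dimension $n$ (\cite{AG1}, Appendix~D).

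\begin{Lm}\label{Lm_nilp}
The scheme $\Nilp_U$ is a flat relative complete intersection in $T^*U$ over $R_0$. On each fibre, the multiplicity of the zero section in $[\Nilp_U]$ is $\prod_i d_i^{(2d_i-1)(g-1)}$.
\end{Lm}
\begin{Prf}
Let $d$ be the relative dimension of $U\to\Bun$, and $z$ the dimension of the center of $G$. Then $n=d+(g-1)\dim G$. The Lie algebra of the connected center gives a subbundle of $T(U/\Bun)$ which maps to zero in $TU$. So the Higgs fields are locally defined by $d-z$ equations. The Hitchin base has rank $(g-1)\dim G+z$. Thus $\Nilp_U$ is defined by $n$ equations in a smooth scheme of relative dimension $2n$. The first claim follows from the dimension of the fibres.

Over a generic point of a fibre of $U$, the cone $\Nilp_U$ is finite, hence supported at $0$. By the above count, the Hitchin map there is a finite map between vector spaces of the same dimension. It has $h^0(\Omega^{d_i})$ components of degree $d_i$ for each $i$. Apply Bezout's theorem.
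\end{Prf}

The same count applies to any curve of genus $g$ over $\CCC$. Taking closures and intersecting with the special fibre defines a specialization map $\on{sp}$ from cycles on $T^*U_K$ to cycles on $T^*U_k$. By flatness,
\begin{equation}\label{sp_nilp}
\on{sp}[\Nilp_K]=[\Nilp_k].
\end{equation}

Call $f=(f_1,\ldots,f_m):U\to\A^m$ {\it transversal} if at no geometric point of $U$ does a nontrivial linear combination of the $df_i$ lie in $\Nilp_U$. Such a map is smooth.

\No{1.3} Fix a regular dominant weight $\lambda$. Let $M_1$ be the tensor product of the Weyl module and the dual Weyl module of highest weight $\lambda$ over $R_0$. Let $v$ generate its weight space $2\lambda$, and let $v^*$ be the dual weight covector. The orbit maps of the lines through $v$ and $v^*$ are closed immersions
$$
G/B\to\mathbb P(M_1),\qquad B^-\backslash G\to\mathbb P(M_1^*).
$$
Indeed, in each case one of the two tensor factors gives the embedding by a very ample complete linear system. Let $M_2$ be a $G$-module such that $G\to\End(M_2)$ is a closed immersion.

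Define $C\subset\End(M_1)\times\End(M_2)\times\A^1$ as the reduced closure of the image of
$$
G\times\Gm^2\to \End(M_1)\times\End(M_2)\times\A^1,\qquad (h,a,b)\mapsto(ah,bh,b).
$$
Write its points as $c=(m_1,m_2,\tau)$. The group $\Gm^2$ acts by scaling $m_1$ and $(m_2,\tau)$. The group $G\times G$ acts by $m_i\mapsto h_2m_ih_1^{-1}$, fixing $\tau$. The open subscheme $\tau\ne0$ is $G\times\A^1\times\Gm$. Let $C^0\subset C$ be the open subscheme where $\delta=\<v^*,m_1v\>$ is invertible.

\begin{Lm}\label{Lm_stab}
1) Any $k$-point of $C$ with $m_1\ne0$ has a $G(k)\times G(k)$-translate in $C^0$.

\noindent 2) There are morphisms $\nu:C^0\to N$ and $\theta:C^0\times B^-\to G$, with $\theta(c,1)=1$, such that $(\nu(c)^{-1}b\,\nu(c),\ \theta(c,b))$ fixes $c$ for all $(c,b)\in C^0\times B^-$.
\end{Lm}
\begin{Prf}
1) Extend the point to a point of $C$ over a complete discrete valuation ring, with uniformizer $\varpi$, whose generic point lies in $G\times\Gm^2$. By the Cartan decomposition we may assume after translation that $m_1=a\mu(\varpi)$ with $\mu$ an antidominant cocharacter. This matrix is diagonal, and $\delta$ has the least valuation among its entries. Since $m_1$ is nonzero modulo $\varpi$, the entry $\delta$ is a unit. So $\delta$ does not vanish identically on the orbit of the given point.

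2) On $C^0$ the lines through $m_1v$ and $v^*m_1$ are defined. By density they lie in the two closed orbits, and they lie in the big cells because $\delta$ is invertible. This gives morphisms $\nu^-:C^0\to N^-$ and $\nu:C^0\to N$. On the dense open subscheme $C^0\cap(G\times\Gm^2)$ we have $h=\nu^-t\nu$ with $t\in T$.

The endomorphism $\delta^{-1}(\nu^-)^{-1}m_1\nu^{-1}$ is regular on $C^0$. For a simple root $\alpha$ it acts by $\alpha(t)^{-1}$ on the nonzero weight space $2\lambda-\alpha$. So $\alpha(t)^{-1}$ extends to a regular function on $C^0$ for every positive root $\alpha$. Hence $(c,b)\mapsto tbt^{-1}$ extends to a morphism $C^0\times B^-\to B^-$. Set
$$
\theta(c,b)=\nu^-\,(tbt^{-1})\,(\nu^-)^{-1}.
$$
On the dense open subscheme we have $\theta(c,b)h=h\nu^{-1}b\nu$. Since $C^0\times B^-$ is reduced, the pair fixes $c$ everywhere.
\end{Prf}

\No{1.4} Consider triples $(\cE_1,\cE_2,\varphi)$, where $\cE_1,\cE_2$ are $G$-bundles on $X$ and $\varphi=(\varphi_1,\varphi_2,\tau)$ is a section of the associated bundle with fibre $C$. We require that $\varphi_1$ and $(\varphi_2,\tau)$ be nonzero on each geometric fibre of the family of curves. Let $\Bunb$ be the quotient of the stack of such triples by $\Gm^2$.

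The map $\Bunb\to\Bun\times\Bun$ is schematic and proper, since $\Bunb$ is closed in a product of two projectivized cones of sections. The function $\tau$ is constant along $X$. Where it is invertible, $\varphi_2/\tau$ is an isomorphism $\cE_1\to\cE_2$, and $\varphi_1$ is an invertible scalar multiple of it. So the open substack $\tau\ne0$ is $\Bun$, mapping to $\Bun\times\Bun$ by the diagonal $\Delta$.

For a chart $U$ set $\cY=U\times_{\Bun}\Bunb$, the fibre product being taken along $\cE_1$. Let $\cY^0\subset\cY$ be given by $\tau\ne0$. The next result says that, locally in the smooth topology, the pair $(\cY,\cY^0)$ is constant along a transversal map.

\begin{Pp}\label{Pp_key}
Let $f:U\to S=\A^m$ be transversal and $y\in\cY(k)$. There are $R_0$-schemes $\cX,Z$ of finite type, an open subscheme $Z^0\subset Z$, and maps $\gp:\cX\to\cY$, $\gq:\cX\to Z$ such that
\begin{itemize}
\item $\gp$ is smooth, and its image contains $y$;
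\item $(f\gp,\gq):\cX\to S\times Z$ is smooth;
\item $\gp^{-1}(\cY^0)=\gq^{-1}(Z^0)$.
\end{itemize}
\end{Pp}
\begin{Prf}
Write $y=(u,\cE_1,\cE_2,\varphi)$.

\Step 1 Let $x\in X(k)$ satisfy $\varphi_1(x)\ne0$. By Lemma~\ref{Lm_stab}, we can trivialize $\cE_1,\cE_2$ at $x$ so that $\varphi(x)\in C^0$. Set
$$
\gb_x=\on{Ad}(\nu(\varphi(x))^{-1})\on{Lie}B^-.
$$
This is a Borel subalgebra of the fibre of $\g_{\cE_1}$ at $x$.

Let $H$ be the space of those linear combinations of the $df_i(u)$ which are Higgs fields. A nonzero $\xi\in H$ is not nilpotent. An element of $\g^*$ annihilating a Borel subalgebra is killed by all invariants of positive degree. So $\xi(x)$ is nonzero on $\gb_x$ for all but finitely many $x$. By induction on $\dim H$, choose distinct points $x_1,\ldots,x_r$ and vectors $v_j\in\gb_{x_j}$ such that
\begin{equation}\label{choice}
\xi\in H,\quad \<\xi(x_j),v_j\>=0\ \mbox{ for all } j\quad\Longrightarrow\quad \xi=0.
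\end{equation}
We may take $v_j=\on{Ad}(\nu(\varphi(x_j))^{-1})\,d\beta_j(1)$, where $\beta_j:\Gm\to B^-$ is a morphism with $\beta_j(1)=1$. Indeed, cocharacters of $T$ and the maps $\epsilon\mapsto u_{-\alpha}(\epsilon-1)$ to negative root subgroups give a spanning set of $\on{Lie}B^-$. Lift each $x_j$ to a point of $X(R_0)$.

\Step 2 Choose a smooth map $Z\to\Bunb$ with $Z$ affine, and $z\in Z(k)$ above the image of $y$. We may assume that the map is given by a triple $(\cE_1,\cE_2,\varphi)$ on $X\times Z$. Let $Z^0$ be the locus $\tau\ne0$. By (\cite{DS}, Theorem~2), after an \'etale base change of $Z$ both bundles are Zariski locally trivial. Extend the trivializations of Step~1 to a neighbourhood of each $(x_j,z)$ on which $\varphi$ takes values in $C^0$.

Write $(x,x'_1,\ldots,x'_r)$ for a point of $X\times X^r$. Let $e_j$ be a local equation of the diagonal of $X\times X$ near $(x_j,x_j)$. Set
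$$
\epsilon_j=e_j(x,x'_j)/e_j(x,x_j).
$$
For a small enough open neighbourhood $\cW$ of $w_0=(x_1,\ldots,x_r,z)$ in $X^r\times Z$, we can find open subschemes $O_j\subset X\times\cW$ with the following properties. The set $O_j$ contains the two sections $x_j,x'_j$ and meets none of the sections with another index. The above trivializations are defined on $O_j$, and $\varphi(O_j)\subset C^0$. Finally, $\epsilon_j$ is a unit on $O_j$ away from the two sections.

Let $O\subset X\times\cW$ be the complement of all the sections. On $O\cap O_j$ the pair
$$
\bigl(\nu(\varphi)^{-1}\beta_j(\epsilon_j)\,\nu(\varphi),\ \ \theta(\varphi,\beta_j(\epsilon_j))\bigr)
$$
is an automorphism of $(\cE_1,\cE_2)$ fixing $\varphi$. Reglue by these automorphisms. We get a triple $(\cE'_1,\cE'_2,\varphi')$ on $X\times\cW$, isomorphic to the original one over $O$. Thus the nonvanishing conditions still hold, and $\tau$ is unchanged. This defines a map $a:\cW\to\Bunb$. On the locus where $x'_j=x_j$ for all $j$ the automorphisms are trivial, so there $a$ is the given map $Z\to\Bunb$.

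The map $a$ is smooth at $w_0$. To see this, consider $(\on{pr},a):\cW\to X^r\times\Bunb$. Local equations of the section $(x_1,\ldots,x_r)$ of $X^r$ form a regular sequence on both the source and the target. Modulo this sequence the map is smooth. By the local criterion of flatness it is flat at $w_0$, and its fibre there is smooth. So $(\on{pr},a)$ is smooth at $w_0$, and hence so is $a$. Shrink $\cW$ so that $a$ is smooth.

\Step 3 Set $\cX=\cW\times_{\Bun}U$, using $\cE'_1$. This is a scheme, because $\Delta$ is affine. It has a $k$-point $w$ above $w_0$ and $y$. The map $\gp:\cX\to\cY$ is a base change of $a$, so it is smooth. The projection $\gq:\cX\to\cW\to Z$ is smooth. The third property holds because $\tau$ is unchanged.

It remains to show that $(f\gp,\gq)$ is smooth at $w$, after which we shrink $\cX$. Since $\gq$ is smooth, it suffices to show that $f\gp$ has surjective differential at $w$ on the fibre $\gq^{-1}(z)$. Let $\eta_j\in\H^1(X_k,\g_{\cE_1})$ be the derivative of $\cE'_1$ with respect to $x'_j$ at $w_0$. The image of $T_w\gq^{-1}(z)$ in $T_uU_k$ is the preimage of the span of the $\eta_j$. So its annihilator consists of the Higgs fields orthogonal to all $\eta_j$.

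The derivative of $\epsilon_j$ with respect to $x'_j$ has a simple pole at $x_j$. So $\eta_j$ is represented by a cocycle whose polar part is a simple pole with coefficient a nonzero multiple of $v_j$. By Serre duality, $\<\xi,\eta_j\>$ is a nonzero multiple of $\<\xi(x_j),v_j\>$. By (\ref{choice}), no nontrivial combination of the $df_i(u)$ lies in the annihilator. This is the required surjectivity.
\end{Prf}

\Sect{2. Specialization of automorphic sheaves}

\No{2.1} Let $V$ be a valuation ring of rank one with algebraically closed fraction field $L$ and residue field $\kappa$. For a separated $V$-scheme $Y$ of finite presentation, let $j:Y_L\to Y$ and $\iota:Y_\kappa\to Y$ be the inclusions. Set $\Psi=\iota^*j_*$. We use the following facts from (\cite{HS}, Sect.~3, 4 and Lemma~6.3).

A complex on $Y$ is universally locally acyclic (ULA) over $V$ if and only if it is the image under $j_*$ of a constructible complex. The functor $\Psi$ preserves constructibility and perversity. It commutes with smooth pullback, proper direct image, exterior product and extension of $V$. Over any base, the ULA property can be tested after base change to such rings $V$, and it descends along filtered limits of bases.

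Extend $\Psi$ to $\Shv$, and to stacks, by continuity and smooth descent. For $V=R$ it is the functor $\Sp$ of \cite{GR2}.

\No{2.2} Write $\Shv_\Nilp$ for the subcategory of sheaves with singular support in $\Nilp$. We need three results about it.

\smallskip\noindent
(A) By \cite{AG1}, over $K$ or $k$ the category $\Shv_\Nilp(\Bun)$ is a direct sum of subcategories $\Shv_\Nilp^\gamma$. They are indexed by the semisimple $\check G$-local systems $\gamma$, and the decomposition is determined by the Hecke action.

\smallskip\noindent
(B) By (\cite{AG2}, Sect.~1 and 3), the pairing
$$
\ev(\cF,\cF')=\on{R\Gamma}_c(\Bun_K,\cF\otimes\cF')
$$
is the counit of a self-duality of $\Shv_\Nilp(\Bun_K)$. Its unit ${\bf u}$, viewed on $\Bun_K\times\Bun_K$ by exterior product, is $(\Id\boxtimes\mathsf P)(\Delta_!\Qlb)$. Here $\mathsf P$ is Beilinson's projector. The functor $\Id\boxtimes\mathsf P$ lies in the closure under shifts and colimits of the functors
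\begin{equation}\label{hecke}
\cK\mapsto(\on{id}\times h^{\to})_!\bigl((\on{id}\times h^{\gets})^*\cK\otimes\on{Sat}(Q)\otimes\cA\bigr).
\end{equation}
In this formula $h^\gets,h^\to$ are the projections of the Hecke stack with legs in $X^I$, for a finite set $I$. Further, $Q$ is a finite-dimensional representation of $\check G^I$, and $\cA$ is a constructible complex on $X_K^I$.

\smallskip\noindent
(C) View local systems on $X_k$ as local systems on $X_K$ through the surjection of fundamental groups. Let $\Sigma$ be the set of $\gamma$ with $\Shv^\gamma_\Nilp(\Bun_k)\ne0$, and set
$$
\Shv'_\Nilp(\Bun_K)=\mathop{\oplus}_{\gamma\in\Sigma}\Shv^\gamma_\Nilp(\Bun_K).
$$
By (\cite{GR2}, Sect.~1.3 and 3), $\Sp$ restricts to an equivalence
$$
\Shv'_\Nilp(\Bun_K)\to\Shv_\Nilp(\Bun_k),
$$
compatible with the Hecke and Langlands functors. By \cite{OA}, $\Sigma$ contains all semisimple local systems on $X_k$. This last fact is not used in the present section.

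\begin{Lm}\label{Lm_orth}
If $\cB\in\Shv_\Nilp(\Bun_K)$ and $\Sp\cB=0$, then $\ev(\cB,\cF)=0$ for all $\cF\in\Shv'_\Nilp(\Bun_K)$.
\end{Lm}
\begin{Prf}
By (C), the components of $\cB$ indexed by $\Sigma$ vanish. Write $\gamma\mapsto\gamma^*$ and $Q\mapsto Q^*$ for the twist by the Chevalley involution. The Hecke functors of $Q$ and $Q^*$ are transposes of each other for $\ev$. So the summands indexed by $\gamma$ and $\gamma'$ are orthogonal unless $\gamma'=\gamma^*$. The Chevalley involution of $G$ acts on $\Bun_k$ and exchanges the summands $\gamma$ and $\gamma^*$. Hence $\Sigma^*=\Sigma$, and the claim follows.
\end{Prf}

\No{2.3} Assume that $V$ dominates $R$. Set $S=\A^m$ and fix $s\in S(V)$. Let $Y$ be an algebraic stack locally of finite type over $R_0$, with a map to $S$. Let $i:Y_s\to Y_V$ be the fibre over $s$. For $\cF\in\Shv(Y_K)$ set
$$
\Phi(\cF)=\on{Cone}\bigl(i^*\Psi(\cF_L)\to\Psi(i^*\cF_L)\bigr)\in\Shv(Y_{s,\kappa}).
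$$
By 2.1, the functor $\Phi$ is continuous and preserves constructibility. It commutes with smooth pullback and with proper schematic direct image for maps over $S$. If $Y\times Y'$ maps to $S$ through $Y$, then
\begin{equation}\label{kunneth}
\Phi(\cF\boxtimes\cF')=\Phi(\cF)\boxtimes\Psi(\cF'_L).
\end{equation}
For $Y=S$ we have $\Phi(\Qlb)=0$.

\begin{Th}\label{Th_good}
Let $\cF\in\Shv'_\Nilp(\Bun_K)$ be constructible.

\noindent 1) Let $U$ be a chart and $f:U\to\A^m$ a transversal map. For all $V$ and $s$ as above, $\Phi(\cF|_{U_K})=0$. That is, specialization of $\cF$ commutes with restriction to $f^{-1}(s)$.

\noindent 2) If $\cF$ is perverse, then $\CC(\Sp\cF)=\on{sp}\CC(\cF)$.
\end{Th}

\begin{Prf}{\it of part 1)}
Map $U\times\Bun$ to $S$ by $f$.

\Step 1 Let $\cK$ be the pullback of $\Delta_!\Qlb$ to $U_K\times\Bun_K$. We show that $\Phi(\cK)=0$.

Let $\cK'$ be the extension by zero of the constant sheaf from $\cY^0_K$ to $\cY_K$. Then $\cK$ is its direct image under the proper map $\cY\to U\times\Bun$. In the notation of Proposition~\ref{Pp_key}, $\gp^*\cK'$ is the pullback under the smooth map $(f\gp,\gq)$ of an exterior product $\Qlb\boxtimes\cK''$ on $S_K\times Z_K$. By (\ref{kunneth}), $\gp^*\Phi(\cK')=0$. The images of the maps $\gp$ are open and contain all $k$-points, so they cover $\cY_k$. Hence $\Phi(\cK')=0$ and $\Phi(\cK)=0$.

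\Step 2 The functors (\ref{hecke}) preserve the kernel of $\Phi$ on $U_K\times\Bun_K$. Indeed, $\on{Sat}(Q)$ is supported on a bounded Hecke stack. This stack is defined over $R_0$ and is proper over $\Bun$ via $h^\to$. Locally in the smooth topology it is the product of $\Bun$, via $h^\gets$, with a bounded part of the Beilinson--Drinfeld grassmannian. In this description $\on{Sat}(Q)\otimes\cA$ comes from the second factor. So $\Phi$ kills the sheaf inside the direct image by (\ref{kunneth}), and then it kills the direct image.

By (B) and continuity we get $\Phi({\bf u}|_{U_K\times\Bun_K})=0$.

\Step 3 Let $y$ be a $\kappa$-point of $U_s$. Consider the continuous functor
$$
\phi_y:\Shv_\Nilp(\Bun_K)\to\on{Vect},\qquad \cF'\mapsto\Phi(\cF'|_{U_K})_y.
$$
Set $\cB_y=(\phi_y\otimes\Id)({\bf u})\in\Shv_\Nilp(\Bun_K)$. Since ${\bf u}$ is the unit of the duality, $\phi_y=\ev(\cB_y,\cdot)$.

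By (\ref{kunneth}), $\Psi((\cB_y)_L)$ is the restriction of $\Phi({\bf u}|_{U_K\times\Bun_K})$ to $y\times\Bun_\kappa$. So it vanishes. It is also the pullback of $\Sp\cB_y$ from $k$ to $\kappa$. On each chart this pullback is fully faithful on constructible complexes, hence on their ind-completions. Thus $\Sp\cB_y=0$.

By Lemma~\ref{Lm_orth}, $\phi_y(\cF)=0$. So the constructible complex $\Phi(\cF|_{U_K})$ has zero stalks at all $\kappa$-points, and it vanishes.
\end{Prf}

\No{2.4} For part 2) we pass to finite coefficients. Let $\cF$ be perverse, and let $\cF_U$ be its pullback to $U_K$, shifted so as to be perverse. Choose a torsion-free perverse model $\cF_0$ of $\cF_U$ over the integers of a finite extension of $\mathbb Q_\ell$. Its derived reduction $\bar\cF$ modulo the maximal ideal is perverse. Then $\Sp\bar\cF$ is perverse, so $\Sp\cF_0$ is a torsion-free perverse model of $\Sp\cF_U$.

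A torsion-free perverse model and its reduction have the same singular support as the $\Qlb$-sheaf (\cite{Ba}, Theorem~1.5). So $\bar\cF$ and $\Sp\bar\cF$ are micro-supported on $\Nilp$. By definition, their characteristic cycles are those of $\cF_U$ and $\Sp\cF_U$. Set $\bar\cF_R=j_*\bar\cF$ on $U_R$. This complex is ULA over $R$.

\begin{Lm}\label{Lm_ULA}
Any transversal map $f:U\to\A^1$ is ULA relatively to $\bar\cF_R$.
\end{Lm}
\begin{Prf}
By 2.1 we may test after a base change $s:\Spec V\to\A^1_R$. If $s$ factors through $\A^1_K$ or $\A^1_k$, the claim follows from the bounds on the singular supports. Otherwise $V$ dominates $R$. By 2.1 again, we must show that
$$
b:i^*\Psi(\bar\cF_L)\to\Psi(i^*\bar\cF_L)
$$
is an isomorphism.

The class of the divisor $U_s\subset U_V$ gives a natural map $c_\cA:i^*\cA[-2]\to i^!\cA$ for complexes $\cA$ on $U_V$. There are similar maps on the two fibres. By transversality, these are isomorphisms for $\bar\cF_L$ and for $\Psi(\bar\cF_L)$ (\cite{Sa}, Proposition~8.13). In particular, $i^*\bar\cF_L[-1]\cong i^!\bar\cF_L[1]$ is perverse.

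Take $\cA=j_*\bar\cF_L$. Since $i^!j_*=j_*i^!$, we have
$$
\iota^*i^!\cA=\Psi(i^!\bar\cF_L)\cong\Psi(i^*\bar\cF_L)[-2].
$$
By adjunction, this identifies $\iota^*c_\cA$ with $b[-2]$. The composition of $\iota^*c_\cA$ with the base change map $\iota^*i^!\cA\to i^!\iota^*\cA$ is $c_{\Psi(\bar\cF_L)}$, which is an isomorphism. So $b$ is a split monomorphism. Therefore $\on{Cone}(b)[-1]$ is a direct summand of the perverse sheaf $\Psi(i^*\bar\cF_L[-1])$, and is itself perverse.

The complex $\on{Cone}(b)$ is the reduction of $\Phi(\cF_0)$. By part 1) of the theorem, $\Phi(\cF_0)$ becomes zero after inverting $\ell$. So all stalks of $\on{Cone}(b)$ have Euler characteristic zero. A nonzero perverse sheaf has a nonzero stalk Euler characteristic at a general point of its support. Hence $\on{Cone}(b)=0$.
\end{Prf}

\begin{Prf}{\it of part 2) of Theorem~\ref{Th_good}}
By (\cite{Sa}, Theorem~5.9), $\CC(\Sp\bar\cF)$ is the unique combination of components of $\Nilp_{U,k}$ which satisfies the Milnor formula
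$$
-\on{dimtot}\phi_u(\Sp\bar\cF,f)=(\CC(\Sp\bar\cF),df)_u.
$$
Here $\phi$ denotes vanishing cycles, and $f$ is any function on an \'etale neighbourhood of a point $u\in U(k)$ with at most an isolated $\Nilp$-characteristic point at $u$. We check that $\on{sp}\CC(\bar\cF)$ satisfies this formula.

Lift the neighbourhood and the function to $R_0$, and denote them again by $U$ and $f$. Let $D\subset U$ be the closed subscheme where $df\in\Nilp_U$. After shrinking $U$, the scheme $D$ is quasi-finite over $R_0$ and $D(k)\subset\{u\}$. By Lemma~\ref{Lm_ULA}, $f$ is ULA relatively to $\bar\cF_R$ outside $D$. The complex $\bar\cF_R$ descends to a discrete valuation ring finite over $R_0$, together with this property and its ULA property over the base.

We can now apply the continuity theorem for total dimensions (\cite{Sa}, Proposition~2.16). It concerns a complex locally acyclic over a noetherian base, and a function which is locally acyclic outside a closed subset quasi-finite over the base. It gives
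$$
\on{dimtot}\phi_u(\Sp\bar\cF,f)=\sum_x\on{dimtot}\phi_x(\bar\cF,f),
$$
the sum being over the points $x\in D(K)$ which specialize to $u$. By the Milnor formula over $K$, the right-hand side is $-\sum_x(\CC(\bar\cF),df)_x$. Intersection numbers commute with specialization (\cite{Fu}, 20.3). So this equals $-(\on{sp}\CC(\bar\cF),df)_u$.
\end{Prf}

\Sect{3. Hecke eigensheaves}

\No{3.1} A local system $\sigma$ is irreducible if it has no reduction to a proper parabolic subgroup of $\check G$. Let $\cF_\sigma$ be the object corresponding under the Langlands functor $\LL$ to the direct image of the coefficient field under $\sigma:\on{pt}\to\LS_{\check G}$, shifted as in (\cite{GR1}, 6.1.1). Every eigensheaf with eigenvalue $\sigma$ is the tensor product of $\cF_\sigma$ with a complex of vector spaces.

In characteristic zero, $\cF_\sigma$ is a constructible perverse sheaf, and its first Whittaker coefficient is a line in a degree independent of $\sigma$ (\cite{GR1}, Sect.~6.1, and \cite{GR5}). In characteristic $p$, the theorem of \cite{OA} gives $\sigma\in\Sigma$. Then (C) gives
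\begin{equation}\label{sp_eigen}
\cF_{\sigma,k}=\Sp\cF_{\sigma,K}.
\end{equation}
This is our only use of \cite{OA}. Without it, the next theorem holds for all $\sigma$ admitting a nonzero eigensheaf.

\begin{Th}\label{Th_CC}
Let $G$ be a connected reductive group and $X$ a smooth projective connected curve of genus $g\ge2$ over an algebraically closed field. Assume that the characteristic is zero or satisfies {\rm (H)}. For every irreducible $\check G$-local system $\sigma$ on $X$,
$$
\CC(\cF_\sigma)=[\Nilp].
$$
In characteristic zero this holds in the $\ell$-adic setting and, over $\CCC$, in the Betti and de Rham settings.
\end{Th}

\No{3.2} In 3.2--3.4 we work with D-modules over $\CCC$. The other characteristic zero settings follow by the Riemann--Hilbert correspondence and the Lefschetz principle (\cite{GR1}, Sect.~4, and \cite{GR2}, Sect.~2). We use the following facts, for irreducible $\sigma$.

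\smallskip\noindent
(D) The cycle $\CC(\cF_\sigma)$ is constant on each irreducible component of $\LS_{\check G}$, and equals $[\Nilp]$ on the neutral one (\cite{GR1}, Theorems~6.2.2 and 6.2.3). For $\check G$ semisimple, the irreducible components are indexed by the topological type in $\pi_1(\check G)$ (\cite{BD}, Proposition~2.11.4).

\smallskip\noindent
(E) The Kostant component of $\Nilp$ has multiplicity one in $\CC(\cF_\sigma)$. Indeed, by (\cite{FR}, Theorem~6.1.2.1) this multiplicity is, up to sign, the Euler characteristic of the first Whittaker coefficient (cf. \cite{Ra}, 2.3).

\smallskip
In 3.2 and 3.3 assume that $G$ is semisimple and simply connected, so that $\check G$ is adjoint. Let $\check\alpha_i$ be the simple roots of $\check G$. Each class in $\pi_1(\check G)$ is represented by a dominant weight $\lambda$ of $G$ with $\<\lambda,\check\alpha_i\>\le1$ for all $i$: take a minuscule or zero weight on each simple factor. Fix such a $\lambda$ and a point $x\in X$.

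A {\it $\lambda$-oper} is a $\check G$-bundle on $X$ with a connection $\nabla$ and a Griffiths transversal reduction to the Borel subgroup $\check B$, subject to the following condition. Let $\cL_i$ be the line bundle attached to $\check\alpha_i$, and $c_i\in\H^0(X,\cL_i^{-1}\otimes\Omega)$ the corresponding component of $\nabla$. Then $c_i$ has divisor $\<\lambda,\check\alpha_i\>x$. In particular,
\begin{equation}\label{deg}
\deg\cL_i=2g-2-\<\lambda,\check\alpha_i\>>0,
\end{equation}
and the topological type of the bundle is $-\lambda$. For $\lambda=0$ the next lemma is in (\cite{BD}, Sect.~3.1).

\begin{Lm}\label{Lm_oper}
The local system $\sigma$ underlying a $\lambda$-oper is irreducible and has no nontrivial automorphisms. In particular, $\LS_{\check G}$ is smooth at $\sigma$.
\end{Lm}
\begin{Prf}
Suppose that $\sigma$ reduces to a proper parabolic $\check P$. Take an irreducible representation $Q$ whose highest weight line has stabilizer $\check P$. We get a flat line subbundle $\cL\subset Q_\sigma$, which has degree zero.

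The $\check B$-reduction gives a filtration $Q_\sigma^{\ge j}$ by the height of weights. Let $j$ be maximal with $\cL\subset Q_\sigma^{\ge j}$. At a general point of $X$, the image of $\cL$ in $\on{gr}^j$ is a line. It lies in the closed orbit $\check G/\check P\subset\mathbb P(Q)$, being a limit of points of that orbit under a cocharacter. Since $\cL$ is flat, this line is killed by the principal nilpotent $\sum_ic_i$. A principal nilpotent lies in a unique parabolic subalgebra of each type, so this is the lowest weight line. Thus $\cL$ maps nontrivially to the lowest weight quotient of $Q_\sigma$. By (\ref{deg}) that quotient has negative degree, a contradiction.

By (\ref{deg}), the $\check B$-reduction is the Harder--Narasimhan reduction. So any automorphism of $\sigma$ preserves it, and restricts to an automorphism of an oper on $X-x$. For an adjoint group such an automorphism is trivial (\cite{BD}, Sect.~3.1). Smoothness follows, since $\H^2(X,\check\g_\sigma)$ is dual to $\H^0(X,\check\g_\sigma)=0$.
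\end{Prf}

\No{3.3} Let $V^\lambda$ be the irreducible $G$-module of highest weight $\lambda$. Let $\mathbb V^\lambda$ be the Weyl module induced from it at the critical level, and $\cD_\lambda$ its localization at $x$. This is the twisted D-module on $\Bun$ induced from the vector bundle $\cV$ with fibre $V^\lambda_{\cE,x}$ at $\cE$. We use one more known result.

\smallskip\noindent
(F) The complex $\LL(\cD_\lambda)$ is the direct image of a complex on an ind-scheme over $\LS_{\check G}$ whose points are $\lambda$-opers.

\smallskip\noindent
Indeed, by (\cite{ABC}, Theorem~18.5.2), $\LL$ composed with localization is, up to a shifted line, the following composition. One applies the critical fundamental local equivalence, pulls back from local to global monodromy-free opers, and pushes forward to $\LS_{\check G}$. By \cite{FG}, the local object attached to $\mathbb V^\lambda$ is supported on opers with singularity $\lambda$. Conventions may replace $\lambda$ by its dual weight here, which is harmless since we treat all classes.

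\begin{Pp}\label{Pp_module}
There is a holonomic D-module $\cM_\lambda$ on $\Bun$ such that

\noindent 1) $\CC(\cM_\lambda)=\dim V^\lambda\cdot[\Nilp]$;

\noindent 2) $\cM_\lambda$ is a finite iterated extension of shifts of the $\cF_\sigma$, where the $\sigma$ underlie $\lambda$-opers.
\end{Pp}
\begin{Prf}
1) We follow (\cite{BD}, Sect.~5.1). By the count in Lemma~\ref{Lm_nilp}, $T^*\Bun$ is a complete intersection on each chart, and linear coordinates on the Hitchin base form a regular sequence on it. By the first property, $\cD_\lambda$ is in degree zero, and its order filtration has associated graded $\cO_{T^*\Bun}\otimes\cV$.

The Hitchin base embeds in its analogue for the punctured disc at $x$. Choose homogeneous linear functions $h_1,\ldots,h_e$ on the latter which restrict to a system of coordinates on the former. By the Feigin--Frenkel theorem (\cite{BD}, Sect.~3.7), they are the symbols of central elements $H_1,\ldots,H_e$ of the completed enveloping algebra.

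Filter $\mathbb V^\lambda$ by the Poincar\'e--Birkhoff--Witt filtration, with $V^\lambda$ in degree zero. Then
$$
\on{gr}\mathbb V^\lambda=\on{Sym}\bigl(\g((t))/\g[[t]]\bigr)\otimes V^\lambda.
$$
Since $\g[[t]]$ preserves the filtration, $H_j$ acts on the associated graded as multiplication by the restriction of $h_j$. This filtration induces the order filtration of $\cD_\lambda$. So the $H_j$ are commuting endomorphisms of $\cD_\lambda$ whose symbols are the Hitchin coordinates times the identity of $\cV$.

These symbols form a regular sequence. Hence the Koszul complex of $H_1,\ldots,H_e$ on $\cD_\lambda$ has a single cohomology module $\cM_\lambda$, and $\on{gr}\cM_\lambda=\cO_\Nilp\otimes\cV$. This proves 1).

2) The module $\cM_\lambda$ has nilpotent singular support. So $\LL(\cM_\lambda)$ is a direct sum of complexes $\cA_\gamma$, where $\cA_\gamma$ is set-theoretically supported on the closed substack of local systems with semisimplification $\gamma$ (\cite{AG1}, and \cite{GR1}, Sect.~2.3). The summand $\cA_\gamma$ is the local cohomology of $\LL(\cM_\lambda)$ along this substack.

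If the substack contains no $\lambda$-oper, the local cohomology of $\LL(\cD_\lambda)$ along it vanishes, by (F) and the projection formula. Since $\cM_\lambda$ is built from $\cD_\lambda$ by finitely many cones, $\cA_\gamma=0$ in that case. By Lemma~\ref{Lm_oper}, each remaining $\cA_\gamma$ is a quasi-coherent complex supported at a single smooth point without automorphisms. On such complexes, the functor of global sections is t-exact and conservative.

The global sections of $\LL(\cM_\lambda)$ form the first Whittaker coefficient of $\cM_\lambda$. This is finite-dimensional: it is the de Rham cohomology of a holonomic complex on a stack of finite type with unipotent stabilizers. So almost all $\cA_\gamma$ vanish, and the others are bounded with cohomology of finite length. As $\LL$ is an equivalence, 2) follows.
\end{Prf}

\No{3.4} \begin{Prf}{\it of Theorem~\ref{Th_CC}}

\Step 1 Let $G$ be semisimple and simply connected over $\CCC$. Choose $\lambda$ as in 3.2 so that $\lambda$-opers have the topological type of $\sigma$. By (D), all the eigensheaves in Proposition~\ref{Pp_module} have the same cycle as $\cF_\sigma$. So
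$$
\dim V^\lambda\cdot[\Nilp]=c\cdot\CC(\cF_\sigma)
$$
for some integer $c$. Apply (E) to $\sigma$ and to a neutral irreducible local system, whose cycle is $[\Nilp]$. We find that the Kostant component has multiplicity one both in $\CC(\cF_\sigma)$ and in $[\Nilp]$. Hence $c=\dim V^\lambda$ and $\CC(\cF_\sigma)=[\Nilp]$.

\Step 2 Let $G$ be any reductive group over $\CCC$. Write $\chi_\sigma$ for the function on $\Bun$ given by the stalk Euler characteristics of $\cF_\sigma$. Over $\CCC$ this function and the characteristic cycle determine each other. By (D), it suffices to show that $\chi_\sigma$ is independent of $\sigma$.

Let $G'$ be the simply connected cover of $[G,G]$. The $!$-pullback under $\Bun_{G'}\to\Bun$ commutes with the Hecke functors of $\check G_{ad}$. It also commutes with the first Whittaker coefficient, because the stack defining that coefficient is the same for $G$ and $G'$. So it sends $\cF_\sigma$ to $\cF_{\sigma_{ad}}$, up to a shift independent of $\sigma$. The $!$- and $*$-pullbacks have the same stalk Euler characteristics. By Step~1, $\chi_\sigma$ is independent of $\sigma$ on the image of $\Bun_{G'}$.

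Let $Z_G^0$ be the connected center. The Hecke property for central cocharacters shows that $\chi_\sigma$ is invariant under twisting by $Z_G^0$-bundles. A bundle in the neutral component of $\Bun$ lifts along the isogeny $G'\times Z_G^0\to G$, since the obstruction is topological. So $\chi_\sigma$ is independent of $\sigma$ on the neutral component.

For any other component, choose an irreducible representation $Q$ of $\check G$ whose Hecke correspondence at $x$ links it to the neutral one. On that component, the Hecke property expresses $\dim Q\cdot\chi_\sigma$ through $\chi_\sigma$ on the neutral component. The expression is an integral with respect to the Euler characteristic over a Schubert variety, against the Euler function of the Satake sheaf. It is therefore independent of $\sigma$.

\Step 3 In characteristic $p$, lift $X$ as in 1.1. The local system $\sigma$ remains irreducible on $X_K$, since its monodromy group is unchanged. By (\ref{sp_eigen}), Theorem~\ref{Th_good}, Step~2 and (\ref{sp_nilp}),
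$$
\CC(\cF_{\sigma,k})=\on{sp}\CC(\cF_{\sigma,K})=\on{sp}[\Nilp_K]=[\Nilp_k].
$$
\end{Prf}

\No{3.5} Recall that a $G$-bundle is {\it very stable} if it has no nonzero nilpotent Higgs field. Such bundles form a dense open substack of $\Bun$.

\begin{Cor}
Under the assumptions of Theorem~\ref{Th_CC}, the restriction of $\cF_\sigma$ to the very stable locus is a shifted local system of rank
$$
\prod_i d_i^{(2d_i-1)(g-1)}.
$$
In characteristic $p$, let $\cE\in\Bun(R)$ have very stable reduction. Then specialization identifies the stalk of $\cF_{\sigma,k}$ at $\cE_k$ with the stalk of $\cF_{\sigma,K}$ at $\cE_K$.
\end{Cor}
\begin{Prf}
On the very stable locus the singular support is the zero section. So the first claim follows from Theorem~\ref{Th_CC} and Lemma~\ref{Lm_nilp}. For the second, lift $\cE$ to an $R$-point of a chart. A system of \'etale coordinates is transversal near this point. Apply part 1) of Theorem~\ref{Th_good} with $V=R$.
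\end{Prf}

For $G=\on{GSp}_4$ the degrees are $1,2,4$, and the rank is $2^{3(g-1)}\cdot4^{7(g-1)}=2^{17(g-1)}$.

\begin{Cor}
Every irreducible perverse sheaf on $\Bun_k$ with nilpotent singular support is the specialization of a unique irreducible perverse sheaf $\cF\in\Shv'_\Nilp(\Bun_K)$. Its characteristic cycle is $\on{sp}\CC(\cF)$.
\end{Cor}
\begin{Prf}
The equivalence in (C) is t-exact, so it matches the simple objects of the two hearts. These hearts are closed under subobjects in the category of ind-perverse sheaves. A nonzero ind-perverse sheaf contains a nonzero constructible one, so the simple objects are constructible. Apply part 2) of Theorem~\ref{Th_good}.
\end{Prf}

\end{document}
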